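\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\bP}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\av}{av}

\begin{document}

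\title[Focusing NLS with Gaussian free field data]{Blow-up for the focusing cubic Schr\"odinger equation with Gaussian free field initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Wick ordered focusing cubic Schr\"odinger equation on the two dimensional torus, with initial data drawn from the Gaussian free field. Such data have infinite mass and lie below the scaling critical space $L^2$. Bourgain's theory provides local solutions almost surely, and in the defocusing case these are almost surely global. We prove that in the focusing case they blow up before any given time $T\le 1$ with probability at least $e^{-C/T}$. This holds at every temperature, and no cutoff on the renormalized mass prevents blow-up. The result follows from a stability theorem: with high probability, a concentrated bubble placed on top of the free field collapses, at a rate between the self-similar and log-log rates. The proof also covers slightly rougher Gaussian fields. It uses the spectral property of Merle and Rapha\"el, as verified by Fibich, Merle and Rapha\"el.
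\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Wick ordered focusing cubic Schr\"odinger equation on $\T^2=(\R/2\pi\Z)^2$,
\begin{equation}\label{nls}
\left\{\begin{aligned}
&i\partial_tu+\Delta u+\bigl(|u|^2-2\av(|u|^2)\bigr)u=0,\\
&u|_{t=0}=u_0,
\end{aligned}\right.
\end{equation}
where $\av$ denotes the average over $\T^2$. Solutions in $H^1$ conserve the mass, energy and momentum
\[
M(u)=\int|u|^2,\qquad E(u)=\frac12\int|\nabla u|^2-\frac14\int|u|^4,\qquad P(u)=\operatorname{Im}\int\bar u\nabla u .
\]
For solutions of finite mass, multiplication by $e^{2it\av(|u|^2)}$ turns \eqref{nls} into the usual cubic equation $i\partial_tu+\Delta u+|u|^2u=0$, whose critical space is $L^2$. We are interested in the random data
\begin{equation}\label{data}
f^\omega(x)=A\sum_{n\in\Z^2}\frac{g_n(\omega)}{\la n\ra^{\alpha}}e^{in\cdot x},
\end{equation}
where $A>0$ and the $g_n$ are independent standard complex Gaussians. The main case is $\alpha=1$, the Gaussian free field, where $A^2$ plays the role of the temperature. For $\alpha\le1$ we have $f^\omega\notin L^2$ almost surely.

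The free field is the reference measure in the statistical mechanics of \eqref{nls}, a subject which goes back to Lebowitz, Rose and Speer \cite{LRS}. In one dimension, the Gibbs measure of the focusing mass critical equation exists under a mass cutoff up to the threshold for blow-up \cite{LRS,B94,OST}. In two dimensions there are two basic results, both from 1996. Bourgain \cite{B96} constructed local solutions for almost every sample of the free field, by an argument which does not depend on the sign of the nonlinearity. For the defocusing equation he extended them globally using the invariant Gibbs measure. Brydges and Slade \cite{BS} proved that the focusing Gibbs measure cannot be normalized, even with a cutoff on the renormalized mass
\[
\mathfrak M(f)=(2\pi)^2\sum_{n}\bigl(|\widehat f(n)|^2-A^2\la n\ra^{-2\alpha}\bigr).
\]
This removes the known route to global solutions, but it does not decide the dynamical question: \emph{are the solutions of the focusing equation \eqref{nls} with free field data almost surely global?} As far as we know, this has remained open. We show that the answer is negative.

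Blow-up is well understood for more regular data near the ground state $Q$, the positive radial decaying solution of $\Delta Q-Q+Q^3=0$ on $\R^2$. After Perelman's construction in one dimension \cite{Per}, Merle and Rapha\"el \cite{MR05,MR03,MR06,R05} described an open set of $H^1$ data whose solutions concentrate $Q$ at the log-log scale
\[
\lambda(t)\sim\Bigl(\frac{T-t}{\log|\log(T-t)|}\Bigr)^{1/2}.
\]
For blow-up on domains, see \cite{BGT,PR}. Colliander and Rapha\"el \cite{CR} proved that the log-log regime is stable in $H^s(\R^2)$ for every $s>0$. Extensions to higher dimensions are due to Sun and Zheng \cite{SZ} and to Ma, Miao, Song and Zheng \cite{MMSZ}. When a Gaussian measure has full support in a space where some blow-up regime is stable, blow-up has positive probability; see \cite{OAI} for a recent use of this principle with smooth data. It does not apply to the free field, which gives measure zero to $L^2$.

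The probabilistic stability of coherent structures for focusing equations below the critical regularity was first studied by Kenig and Mendelson \cite{KM}, for the soliton of the energy critical wave equation. Bringmann \cite{Br20} then treated the ODE blow-up of the same equation, and Camps \cite{Camps} treated small ground states of a Schr\"odinger equation with a potential. The work closest to ours is that of Fan and Mendelson \cite{FM}. They proved that log-log blow-up on $\R^2$ survives, with high probability, certain structured random perturbations in $L^2(\R^2)$. Their perturbations have finite mass and disperse. The free field on $\T^2$ has neither property.

\subsection{Statement of the main theorems and discussion of methods}
Throughout the paper
\[
\alpha\ge\alpha_0:=1-10^{-6},\qquad s=\tfrac1{100},\qquad F(t)=e^{it\Delta}f^\omega .
\]
We have not tried to optimize these numbers. Almost surely, for every $v_0\in H^s$, equation \eqref{nls} with data $u_0=f^\omega+v_0$ has a maximal solution $u=F+v$ with $v\in C([0,T_*);H^s)$. If $T_*=T_*(u_0)$ is finite, then $\|v(t)\|_{H^s}\to\infty$ as $t\to T_*$. The precise statement, including uniqueness, is Corollary \ref{cor:lwp}.

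\begin{theorem}\label{thm:main}
Let $\alpha\ge\alpha_0$ and $A>0$. There are $C,c>0$ such that for all $0<T\le1$,
\begin{equation}\label{tail}
\exp(-CT^{-\alpha})\le\bP\bigl(T_*(f^\omega)\le T\bigr)\le C\exp(-cT^{-1/12}).
\end{equation}
The event $\{T_*(f^\omega)\le T\}$ still has positive probability after conditioning on $f^\omega\in\mathcal O$, for any nonempty open set $\mathcal O\subset H^{-1}(\T^2)$. If $\alpha\le1$, the same holds after conditioning on $\mathfrak M(f^\omega)\in I$, for any nonempty open interval $I\subset\R$.
\end{theorem}

The upper bound in \eqref{tail} comes from the local theory and is of the type found in \cite{B96}. The remaining assertions come from the following stability theorem. Fix a smooth radial cutoff $\chi$ with $0\le\chi\le1$, equal to $1$ on $|x|\le1$ and supported in $|x|\le2$. For a profile $\psi$ on $\R^2$ and a function $h$ on $\T^2$, set
\[
[\psi]_{\lambda,x_0,\gamma}(x)=\chi(x-x_0)\frac{e^{i\gamma}}{\lambda}\psi\Bigl(\frac{x-x_0}{\lambda}\Bigr),\qquad \|h\|_{H^1_\lambda}=\|h\|_{L^2}+\lambda\|\nabla h\|_{L^2}.
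\]
We regard $[\psi]_{\lambda,x_0,\gamma}$ as a function on $\T^2$.

\begin{theorem}\label{thm:bubble}
Let $\alpha\ge\alpha_0$, $A>0$, and let $\delta>0$ be small. There are a radial $\varphi\in C_c^\infty(\R^2)$ with $\|\varphi-Q\|_{H^1}\le\delta$ and constants $\lambda_*,C,c>0$ with the following property. For every $0<\mu\le\lambda_*$ there is an event $\Omega_\mu$ with
\[
\bP(\Omega_\mu)\ge1-C\exp(-c\mu^{-2/15})
\]
such that for $\omega\in\Omega_\mu$ and all $\|r_0\|_{H^s}\le1$, the solution of \eqref{nls} with data
\[
u_0=f^\omega+[\varphi]_{\mu,0,0}+r_0
\]
blows up at a time $T_*\sim\mu^2$. For $0\le t<T_*$,
\begin{equation}\label{decomp}
u(t)=F(t)+[Q]_{\lambda(t),x(t),\gamma(t)}+\xi(t)+z(t),\qquad \|\xi(t)\|_{H^1_{\lambda(t)}}\le\delta,\quad\|z(t)\|_{H^s}\le3 .
\end{equation}
Here $x(t)$ converges as $t\to T_*$, we have $\|u(t)-F(t)\|_{H^s}\sim\lambda(t)^{-s}$, and
\begin{equation}\label{rate}
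\Bigl(\frac{T_*-t}{\log|\log(T_*-t)|}\Bigr)^{1/2}\lesssim\lambda(t)\lesssim(T_*-t)^{1/2}.
\end{equation}
\end{theorem}

\begin{remark}
The random field is not assumed to be small. The events $\Omega_\mu$ increase as $\mu$ decreases, so almost every sample is driven to blow-up by every sufficiently concentrated copy of $\varphi$.
\end{remark}

\begin{remark}
The singularity is visible in $u$ itself. The function $F$ is almost surely bounded in the Besov space $B^{s-1}_{\infty,\infty}$, which contains $H^s$. Testing \eqref{decomp} against $[Q]_{\lambda,x,\gamma}$, whose $B^{1-s}_{1,1}$ norm is $O(\lambda^s)$, gives $\|u(t)\|_{B^{s-1}_{\infty,\infty}}\sim\lambda(t)^{-s}$ near $T_*$.
\end{remark}

\begin{remark}
The first inequality in \eqref{rate} is the log-log upper bound on the blow-up speed. We do not prove the matching bound, nor that blow-up is almost sure. Like \cite{MR03,CR,FM}, we use the spectral property stated in Theorem \ref{thm:spec}, whose published proof in dimension two \cite{FMR} is numerically assisted.
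\end{remark}

We now describe the proof. Its plan is taken from Kenig and Mendelson \cite{KM}: subtract the linear evolution of the random data, record all probabilistic information in a single norm, and solve a deterministic forced problem around a modulated soliton. As in their work, the low frequencies of the perturbation join the finite energy component, and only the high frequencies are treated as rough.

In \cite{KM} the scale of the soliton stays close to one. The frequency splitting is therefore made once, using the distorted Fourier transform of a fixed linearized operator. Here the scale tends to zero and no fixed operator is available. Instead we repeat the splitting on each time interval of length slightly less than $\lambda^2$, at the frequency $\lambda^{-1-s/2}$. Above this frequency the linearized flow agrees with the free flow up to a positive power of $\lambda$, see \eqref{highfreq}. This is a version of Bourgain's high-low method \cite{B98}, and it replaces the $I$-method used in \cite{CR,FM}. The finite energy component becomes a chain of exact $H^1$ solutions, separated by jumps of relative size $\lambda^{c}$. The rough component stays bounded in $H^s$ up to the blow-up time.

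Two facts close the iteration. First, the free field is subcritical at the scale of the bubble, although it has infinite mass. On an interval of length $\tau\le\lambda^2$, every term containing $F$ gains $\tau^{1/8}$, and this beats the $H^s$ norm $\lambda^{-s}$ of the bubble. Since the size of the gain relative to $s$ matters, we prove the required estimates rather than quote them from \cite{B96}. Our tool is the random tensor estimate of Deng, Nahmod and Yue \cite{DNY}. Second, the local virial inequality of Merle and Rapha\"el \cite{MR03} tolerates errors of size $\lambda^c$. This observation is due to Colliander and Rapha\"el \cite{CR}.

Finally, the bubble is smooth, so adding it to $f^\omega$ does not change the null sets of the law. The Cameron--Martin theorem then converts Theorem \ref{thm:bubble} into Theorem \ref{thm:main}.

\subsection*{Organization of paper}
Section \ref{sec:prelim} collects the results we quote. Section \ref{sec:mod} develops the modulation theory for $H^1$ solutions on the torus. Sections \ref{sec:det} and \ref{sec:prob} contain the deterministic and probabilistic trilinear estimates. In Section \ref{sec:iter} we carry out the contraction argument and the iteration, and prove the two theorems. The random matrix bounds are proved in the Appendix.

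\subsection*{Notation}
We write $\la f,g\ra=\operatorname{Re}\int f\bar g$, $\la n\ra=(1+|n|^2)^{1/2}$ and $\Lambda=1+y\cdot\nabla$. In Sections \ref{sec:prelim} and \ref{sec:mod}, $\eps_1,\eps_2$ are the real and imaginary parts of $\eps$. The letters $L,N,R$ denote dyadic integers. The sharp projection to $L/2<|n|\le L$ is $P_L$, with $P_1$ the projection to $|n|\le1$, and $u_L=P_Lu$. We fix
\[
\eta=\frac s{20},\qquad\theta=10^{-5},\qquad\beta=\frac12+10^{-8}.
\]
Constants in probabilistic estimates may depend on $A$ and $\alpha$.

\section{Preliminaries}\label{sec:prelim}

Let $\cL_+=-\Delta+1-3Q^2$ and $\cL_-=-\Delta+1-Q^2$. We use the identities
\begin{equation}\label{alg}
\begin{gathered}
\cL_-(|y|^2Q)=-4\Lambda Q,\qquad\cL_-(yQ)=-2\nabla Q,\\
\la Q,\Lambda Q\ra=0,\qquad\la Q,\Lambda^2Q\ra=-\|\Lambda Q\|_{2}^2,\qquad\la|y|^2Q,\Lambda Q\ra=-\|yQ\|_2^2 .
\end{gathered}
\end{equation}
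We also use Weinstein's coercivity estimates \cite{W85}. For real $g\in H^1(\R^2)$,
\begin{equation}\label{wein}
\begin{split}
\la\cL_+g,g\ra&\ge c\|g\|_{H^1}^2-C\bigl(\la g,Q\ra^2+\la g,\Lambda Q\ra^2+|\la g,yQ\ra|^2\bigr),\\
\la\cL_-g,g\ra&\ge c\inf_{\rho\in\R}\|g-\rho Q\|_{H^1}^2 .
\end{split}
\end{equation}
Define
\[
\|\eps\|_*^2=\int|\nabla\eps|^2+\int|\eps|^2e^{-|y|},\qquad \cH(\eps)=\int|\nabla\eps|^2+\int Q\,(y\cdot\nabla Q)(3\eps_1^2+\eps_2^2).
\]

\begin{theorem}[Spectral property, \cite{MR05,FMR}]\label{thm:spec}
There are $c,C>0$ such that for $\eps\in H^1(\R^2)$,
\begin{align*}
\cH(\eps)\ge c\|\eps\|_*^2-C\bigl(&\la\eps_1,Q\ra^2+\la\eps_1,\Lambda Q\ra^2+|\la\eps_1,yQ\ra|^2\\
&+\la\eps_2,\Lambda Q\ra^2+\la\eps_2,\Lambda^2Q\ra^2+|\la\eps_2,\nabla Q\ra|^2\bigr).
\end{align*}
\end{theorem}

Next we recall the almost self-similar profiles of \cite{MR03}, in the form given in \cite[Lemma 2.3]{MRS}.

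\begin{lemma}\label{lem:Qb}
For small $|b|$ there are smooth radial functions $Q_b$, continuously differentiable in $b$, with
\begin{equation}\label{Qb}
\Delta Q_b-Q_b+ib\Lambda Q_b+|Q_b|^2Q_b=-\Psi_b .
\end{equation}
The functions $Q_b-Q$ and $\partial_bQ_b+\frac i4|y|^2Q$ are $O(|b|e^{-c|y|})$, and $\Psi_b=O(e^{-c_1/|b|}\la y\ra^{-10})$. The same bounds hold for their derivatives in $y$ up to order ten.
\end{lemma}

Write $E'(Q_b)=-\Delta Q_b-|Q_b|^2Q_b=-Q_b+ib\Lambda Q_b+\Psi_b$, and let
\[
\cM_b\eps=-\Delta\eps+\eps-ib\Lambda\eps-2|Q_b|^2\eps-Q_b^2\bar\eps .
\]
This operator is symmetric for $\la\cdot,\cdot\ra$. Pairing \eqref{Qb} with $\Lambda Q_b$, and differentiating \eqref{Qb} along the scaling $\nu Q_b(\nu y)$, we obtain
\begin{equation}\label{Qbid}
|E(Q_b)|+\|\cM_b\Lambda Q_b-2E'(Q_b)\|_{2}\lesssim e^{-c_1/|b|}.
\end{equation}

The space $X^{\sigma,\beta}$ has norm $\|\la n\ra^\sigma\la\nu+|n|^2\ra^\beta\widetilde u(\nu,n)\|_{L^2_\nu\ell^2_n}$, where $\widetilde u$ is the space-time Fourier transform. For an interval $J=[t_0,t_0+\tau]$ with $\tau\le1$, we denote the restriction norm on $J$ by $\|u\|_{X^\sigma}$. Uniformly in $J$,
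\begin{equation}\label{lin}
\begin{gathered}
\|u\|_{C(J;H^\sigma)}\lesssim\|u\|_{X^\sigma},\qquad\|e^{i(t-t_0)\Delta}g\|_{X^\sigma}\lesssim\|g\|_{H^\sigma},\\
\Bigl\|\int_{t_0}^te^{i(t-t')\Delta}G(t')\,dt'\Bigr\|_{X^\sigma}\lesssim\|\mathbf 1_JG\|_{X^{\sigma,\beta-1}},
\end{gathered}
\end{equation}
see \cite[Section 2.6]{Tao}. Bourgain's Strichartz estimate \cite{B93} states that if $\widehat g$ is supported in a square of side $O(R)$, with any center, then for every $\kappa>0$,
\begin{equation}\label{str}
\|e^{it\Delta}g\|_{L^4(J\times\T^2)}\lesssim_\kappa R^\kappa\|g\|_2 .
\end{equation}

\section{Modulation theory on the torus}\label{sec:mod}

This section concerns exact $H^1$ solutions of \eqref{nls}. The computations are those of \cite{MR05,MR03}, localized in the spirit of \cite{PR}. We include them because we need a form that can be restarted after each jump.

We consider functions of the form
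\begin{equation}\label{geom}
a(x)=[Q_b]_{\lambda,x_0,\gamma}(x)+\frac{e^{i\gamma}}\lambda\eps\Bigl(\frac{x-x_0}\lambda\Bigr),
\end{equation}
where $\eps$ is defined on the torus $\lambda^{-1}\T^2$. On this torus every profile is understood to be multiplied by $\chi(\lambda y)$. Because of exponential decay, this changes the identities of Section \ref{sec:prelim} by $O(\lambda^{10})$. We impose
\begin{equation}\label{orth}
\la\eps,\Lambda Q_b\ra=\la\eps,yQ_b\ra=\la\eps,i\Lambda^2Q_b\ra=\la\eps,i\Lambda Q_b\ra=0 .
\end{equation}
Let $\cU_\delta$ be the set of functions \eqref{geom} which satisfy \eqref{orth} and $\lambda+|b|+\|\eps\|_{H^1}\le\delta$.

Uniformly in $\lambda\le1$, the Poincar\'e and Gagliardo--Nirenberg inequalities give
\begin{equation}\label{poin}
\|e^{-c|y|}\eps\|_{L^p}\lesssim_{c,p}\|\eps\|_*\quad(2\le p<\infty),\qquad\|\eps\|_4^4\lesssim\|\eps\|_2^2\bigl(\|\nabla\eps\|_2^2+\lambda^2\|\eps\|_2^2\bigr).
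\end{equation}
Moreover, \eqref{wein} and Theorem \ref{thm:spec} hold on $\lambda^{-1}\T^2$ with an additional error $O(\lambda^2)$, for functions of bounded $H^1$ norm. To see this, apply them to $\chi_\lambda\eps$, where $\chi_\lambda=\chi(\lambda\,\cdot)$, and use
\[
\int|\nabla\eps|^2=\int|\nabla(\chi_\lambda\eps)|^2+\int(1-\chi_\lambda^2)|\nabla\eps|^2+O(\lambda^2\|\eps\|_2^2).
\]

\begin{lemma}\label{lem:tube}
Let $\delta_0>0$ be a sufficiently small absolute constant, and let $a\in\cU_{\delta_0}$.
\begin{enumerate}
\item[(i)] If $\|h\|_{H^1_\lambda}\le\delta_0$, then $a+h$ has a locally unique decomposition \eqref{geom}, \eqref{orth}, whose parameters are $C^1$ functions of $h$. The quantities $\log\lambda$, $b$, $\la\eps,|y|^2Q_b\ra$ and $\|\eps\|_{H^1}$ change by $O(\|h\|_{H^1_\lambda})$, and $x_0$ changes by $O(\lambda\|h\|_{H^1_\lambda})$.
\item[(ii)] We have $b^2+\|\eps\|_{H^1}^2\lesssim(M(a)-M(Q))_++\lambda^2(1+|E(a)|)$.
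\end{enumerate}
\end{lemma}

\begin{proof}
Write \eqref{orth} in the variable $x$, so that derivatives in the parameters fall only on profiles. Up to $O(\delta_0)$ and nonzero factors, the Jacobian in the rescaled parameters is the matrix of pairings of $(\Lambda Q,\nabla Q,iQ,i|y|^2Q)$ with $(\Lambda Q,yQ,i\Lambda^2Q,i\Lambda Q)$. By parity and \eqref{alg}, it is triangular and invertible. The implicit function theorem gives (i).

For (ii), put $d=|b|+\|\eps\|_{H^1}$ and $\zeta=Q_b-Q+\eps=\eps-\frac{ib}4|y|^2Q+O(b^2)$. Denote the right side of (ii) by $D$; note that $D\lesssim1$. Expanding the mass and the energy at $Q$ gives
\begin{align*}
M(a)-M(Q)&=2\la\zeta_1,Q\ra+O(d^2+\lambda^2),\qquad\lambda^2E(a)=-\la\zeta_1,Q\ra+O(d^2+\lambda^2),\\
2\lambda^2E(a)+M(a)-M(Q)&=\la\cL_+\zeta_1,\zeta_1\ra+\la\cL_-\zeta_2,\zeta_2\ra+O(d^3+\lambda^2).
\end{align*}
Thus $|\la\zeta_1,Q\ra|\lesssim D+d^2$, while $\la\zeta_1,\Lambda Q\ra$ and $\la\zeta_1,yQ\ra$ are $O(d^2)$ by \eqref{orth}. By \eqref{wein} there is $\rho\in\R$ with
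\[
\|\zeta_1\|_{H^1}^2+\|\zeta_2-\rho Q\|_{H^1}^2\lesssim D+d^3 .
\]
Pair $\zeta_2-\rho Q$ first with $\Lambda Q$ and then with $\Lambda^2Q$. By \eqref{alg} and \eqref{orth}, this bounds $b^2$ and then $\rho^2$ by $C(D+d^3)$. Hence $d^2\lesssim D+d^3$, which proves (ii).
\end{proof}

For $a\in\cU_{\delta_0}$ we set
\[
\cE=1+|E(a)|+|P(a)|^2,\qquad\Theta=\lambda^2\cE+e^{-c_1/|b|},\qquad q=\frac{\la\eps,|y|^2Q_b\ra}{\|yQ\|_2^2}.
\]
Note that $\Theta\lesssim1$. A dot denotes the rescaled time derivative $\lambda^2\frac d{dt}$.

\begin{proposition}\label{prop:virial}
There is an absolute constant $C_1$ such that the following holds when $\delta_0$ is small enough. Define the corrected logarithmic scale $\ell=\log(1/\lambda)-q+C_1b$. If $a(t)$ is an $H^1$ solution of \eqref{nls} which stays in $\cU_{\delta_0}$ and has $b>0$, then
\begin{equation}\label{ode}
\dot b\ge-C\Theta,\qquad\dot\ell\ge\frac b2-C\Theta,\qquad|\dot b|+|\dot\ell|+\frac{|\dot\lambda|+|\dot x_0|}\lambda\lesssim1 .
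\end{equation}
\end{proposition}

\begin{proof}
Let $w=Q_b+\eps$, and put
\[
\mathsf m=\frac{\dot\lambda}\lambda+b,\qquad\mathsf p=\frac{\dot x_0}\lambda,\qquad\mathsf g=\dot\gamma-1+2\lambda^2\av(|a|^2).
\]
Up to the cutoff errors, the equation on $|y|<\pi/\lambda$ is
\begin{equation}\label{epseq}
i\dot b\,\partial_bQ_b+i\dot\eps-\cM_b\eps+\mathcal R=i\mathsf m\Lambda w+i\mathsf p\cdot\nabla w+\mathsf gw+\Psi_b,
\end{equation}
where $\mathcal R=2Q_b|\eps|^2+\bar Q_b\eps^2+|\eps|^2\eps$. Pair \eqref{epseq} with $i\psi$ for each profile $\psi$ in \eqref{orth}, and use $\la\dot\eps,\psi\ra=-\dot b\la\eps,\partial_b\psi\ra$. The resulting linear system has the invertible matrix from Lemma \ref{lem:tube}. By \eqref{poin},
\begin{equation}\label{modeq}
|\dot b|+|\mathsf m|+|\mathsf p|+|\mathsf g|\lesssim\|\eps\|_*+\Theta .
\end{equation}
Since $Q_b$ is radial, expanding the momentum gives
\[
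\lambda P(a)=-2\la\eps_2,\nabla Q\ra+O(\delta_0\|\eps\|_*+\Theta).
\]
The pairing with $iyQ_b$, together with parity and \eqref{alg}, therefore yields
\begin{equation}\label{mom}
|\mathsf p|+|\la\eps_2,\nabla Q\ra|\lesssim\delta_0\|\eps\|_*+\Theta^{1/2}.
\end{equation}
Expanding the energy, and using \eqref{Qbid} and \eqref{poin}, we find
\begin{equation}\label{en}
-2\la\eps,E'(Q_b)\ra=\int|\nabla\eps|^2-\int Q^2(3\eps_1^2+\eps_2^2)+O(\delta_0\|\eps\|_*^2+\Theta).
\end{equation}
In particular, $|\la\eps_1,Q\ra|\lesssim\delta_0\|\eps\|_*+\Theta$.

Now pair \eqref{epseq} with $\Lambda Q_b$. The terms containing $\mathsf m$ and $\mathsf g$ vanish, by the antisymmetry of $\Lambda$ and \eqref{orth}. The term containing $\mathsf p$ is $O(|\mathsf p|\|\eps\|_*)$ by parity. Using \eqref{alg}, \eqref{Qbid}, \eqref{mom} and \eqref{en}, we obtain
\begin{align*}
\Bigl(\frac{\|yQ\|_2^2}4+O(\delta_0)\Bigr)\dot b
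&=-2\la\eps,E'(Q_b)\ra+\la\mathcal R,\Lambda Q_b\ra+O(|\mathsf p|\|\eps\|_*+\Theta)\\
&=\cH(\eps)+O\bigl(\delta_0\|\eps\|_*^2+\Theta^{1/2}\|\eps\|_*+\Theta\bigr).
\end{align*}
Here we used $\la\mathcal R,\Lambda Q_b\ra=\int Q\Lambda Q\,(3\eps_1^2+\eps_2^2)+O(\delta_0\|\eps\|_*^2)$. Four of the six pairings in Theorem \ref{thm:spec} are $O(\delta_0\|\eps\|_*)$ by \eqref{orth}, and the other two were estimated above. Hence
\begin{equation}\label{vir}
\dot b\ge c\|\eps\|_*^2-C\Theta .
\end{equation}

Finally, pair \eqref{epseq} with $i|y|^2Q_b$. By \eqref{alg} and \eqref{orth},
\[
\la\eps,\cM_b(i|y|^2Q_b)\ra=O(|b|\|\eps\|_*+\Theta),\qquad\la\partial_bQ_b,|y|^2Q_b\ra=O(|b|).
\]
With \eqref{modeq}, this gives
\[
\Bigl|\frac{\dot\lambda}\lambda+b+\dot q\Bigr|\lesssim\delta_0|b|+\|\eps\|_*^2+\Theta .
\]
Adding a large multiple $C_1$ of \eqref{vir} proves the second inequality in \eqref{ode}. The third follows from the last display and \eqref{modeq}.
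\end{proof}

We fix $\delta_0$ from now on. Note that $e^{-\ell}\sim\lambda$ on $\cU_{\delta_0}$.

\section{Deterministic estimates on short time intervals}\label{sec:det}

The nonlinearity in \eqref{nls} is $\cN(u,u,u)$, where
\[
\cN(u_1,u_2,u_3)=u_1\bar u_2u_3-\av(u_1\bar u_2)u_3-\av(u_3\bar u_2)u_1 .
\]
Its Fourier coefficient at $n_4$ is
\begin{equation}\label{fourier}
\sum_{\substack{n_1-n_2+n_3=n_4\\ n_2\ne n_1,n_3}}\widehat u_1(n_1)\overline{\widehat u_2(n_2)}\widehat u_3(n_3)\;-\;\widehat u_1(n_4)\overline{\widehat u_2(n_4)}\widehat u_3(n_4).
\end{equation}
We call the last term the diagonal term. For $J=[t_0,t_0+\tau]$ with $\tau\le1$, set
\[
\cI(u_1,u_2,u_3)=i\int_{t_0}^te^{i(t-t')\Delta}\cN(u_1,u_2,u_3)\,dt' .
\]
\emph{All estimates below hold for every ordering of the three arguments.} We write
\[
\Phi=|n_1|^2-|n_2|^2+|n_3|^2-|n_4|^2,\qquad m(L)=\min(1,\tau L^2)^{1/4}.
\]

\begin{lemma}[Transference]\label{lem:transfer}
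Prescribe frequency supports for $u_1,u_2,u_3$, at least two of them contained in $\{|n|\le R\}$. Let some of the $u_j$, possibly none, be fixed free solutions, and let $D$ be the product of their $L^2$ norms. Suppose that
\begin{equation}\label{form}
\sup_{\nu\in\R}\Bigl|\int_Je^{i\nu t}\int_{\T^2}\cN(u_1,u_2,u_3)\bar u_4\,dx\,dt\Bigr|\le B
\end{equation}
whenever the other $u_j$ and $u_4$ are free solutions of unit $L^2$ norm. Then
\[
\|\cI(u_1,u_2,u_3)\|_{X^0}\lesssim R^{\theta/10}B+\tau^{1/2}R^{-10}D
\]
whenever the other $u_j$ have unit $X^0$ norm.
\end{lemma}

\begin{proof}
By \eqref{lin} and duality, it suffices to bound $\int_J\int\cN\bar u_4$ for $\|u_4\|_{X^{0,1-\beta}}\le1$. Split $u_4$ according to whether $\la\nu+|n|^2\ra\le R^{40}$. The high part has $L^2_{t,x}$ norm at most $R^{-15}$, and $\|\cN\|_{L^2(J\times\T^2)}\lesssim\tau^{1/2}R^2D$ by Bernstein's inequality. The low part has $X^{0,\beta}$ norm at most $R^{40(2\beta-1)}\le R^{\theta/10}$. Since $\beta>1/2$, every $u\in X^{0,\beta}$ can be written as $\int e^{i\nu t}e^{it\Delta}g_\nu\,d\nu$ with $\int\|g_\nu\|_2\,d\nu\lesssim\|u\|_{X^{0,\beta}}$. We insert these representations and apply \eqref{form}.
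\end{proof}

\begin{lemma}\label{lem:det}
If $R=\max(L,L')$, then
\begin{equation}\label{D1}
\|\cI(g_L,h_{L'},v)\|_{X^0}\lesssim R^\theta m(L)m(L')\|g_L\|_{X^0}\|h_{L'}\|_{X^0}\|v\|_{X^0}.
\end{equation}
If $g,h$ have frequencies $|n|\le R$ and $N\ge100R$, then
\begin{equation}\label{D2}
\|\cI(g,h,v_N)\|_{X^0}\lesssim R^\theta\Bigl(\tau R+\frac RN+\tau^{1/2}\Bigr)\|g\|_{X^0}\|h\|_{X^0}\|v_N\|_{X^0}.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:transfer}, we need only estimate \eqref{form} for free solutions. In \eqref{D1}, the terms of $\cN$ which contain an average contribute $O(\tau)$, and $\tau^{1/2}\le m(L)m(L')$. For the product term, decompose the frequencies of $v$ and $u_4$ into squares of side $R$. Each square of one function interacts with $O(1)$ squares of the other. Place all four factors in $L^4$, apply \eqref{str}, and sum by Cauchy--Schwarz. The factors $m(L)$, $m(L')$ come from the alternative Bernstein bound $\|g_L\|_{L^4(J\times\T^2)}\lesssim(\tau L^2)^{1/4}\|g_L(t_0)\|_2$.

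For \eqref{D2}, the form \eqref{form} is bounded by a constant times
\[
\sum_{n_1-n_2+n_3=n_4}\min(\tau,|\Phi-\nu|^{-1})\,|\widehat g|\,|\widehat h|\,|\widehat v_N|\,|\widehat u_4| .
\]
Fix the frequencies of $g$ and $v_N$. As the frequency of $h$ varies, one coordinate of $n_4$ keeps a fixed sign and has size $\sim N$. Along each of the $O(R)$ lattice lines in that direction, $\Phi$ is monotone with increments $\gtrsim N$. Thus the sum of the weight over the frequency of $h$ is $O(R\tau+RN^{-1}\log(2R))$. The same bound holds when the frequencies of $h$ and $u_4$ are fixed. Cauchy--Schwarz for the two pairs proves \eqref{D2}.
\end{proof}

We will repeatedly use the following observation. If two inputs have frequency at most $R$ and the third is $v_N$, then the output has frequency $\lesssim\max(N,R)$. If $N\ge100R$, the output has frequency $\sim N$, so these outputs are almost orthogonal.

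Apply \eqref{D1} with $v$ the input of highest frequency. For $0\le\sigma\le1$ we obtain
\begin{equation}\label{tame}
\begin{split}
\|\cI(u_1,u_2,u_3)\|_{X^\sigma}&\lesssim\sum_{(i,j,k)}\sum_{L,L'}(LL')^\theta m(L)m(L')\|P_Lu_j\|_{X^0}\|P_{L'}u_k\|_{X^0}\|P_{\ge\max(L,L')}u_i\|_{X^\sigma}\\
&\le\sum_{(i,j,k)}\|u_i\|_{X^\sigma}\|u_j\|_Y\|u_k\|_Y,
\end{split}
\end{equation}
where $(i,j,k)$ runs over the permutations of $(1,2,3)$, and
\[
\|u\|_Y=\sum_LL^\theta m(L)\|u_L\|_{X^0}.
\]
Summing a geometric series gives
\begin{equation}\label{Ys}
\sum_LL^{\theta-s}m(L)\lesssim\tau^{(s-\theta)/2},\qquad\|u\|_Y\lesssim\tau^{(s-\theta)/2}\|u\|_{X^s}.
\end{equation}

\section{Improved probabilistic estimates}\label{sec:prob}

The next definition contains all the information about the random field that enters the iteration.

\begin{definition}\label{def:adm}
Let $K\ge1$, $f\in H^{-1}(\T^2)$ and $F=e^{it\Delta}f$. We say that $f$ is $K$-admissible if the following holds for every interval $J$ of length $\tau\le1$. Insert $P_{\le L}F$ in one, two or three of the arguments of $\cI$. The resulting multilinear maps on $X^s$ converge in norm as $L\to\infty$, and their limits satisfy
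\begin{equation}\label{adm}
\begin{split}
\|\cI(F,w,v)\|_{X^s}&\le K\tau^{1/8}\|w\|_{X^s}\|v\|_{X^s},\\
\|\cI(F,F,v)\|_{X^s}&\le K\tau^{1/8}\|v\|_{X^s},\\
\|\cI(F,F,F)\|_{X^s}&\le K\tau^{1/8}.
\end{split}
\end{equation}
\end{definition}

\begin{proposition}\label{prop:random}
The field $f^\omega$ is almost surely $K(\omega)$-admissible, for a random variable $K$ with
\[
\bP(K>\rho)\le Ce^{-c\rho^{2/3}},\qquad\rho>0 .
\]
\end{proposition}

The proof uses a random matrix bound in three configurations of inputs, each taken in any order:
\begin{enumerate}
\item[(I)] $F_L,w_{N'},v_N$, where $N'\le N$ and $N'\min(L,N)\le L^{11/10}$;
\item[(II)] $F_L,F_{L'},v$, where $L'\le L$;
\item[(III)] $F_L,F_{L'},F_{L''}$, where $L',L''\le L$.
\end{enumerate}
In (I) we necessarily have $N'\le\min(L,N)$, and hence $N'\le L^{11/20}$. In (I) and (II) we confine the frequency of $v$ to a lattice square $\cC$. In case (I) with $N\le L$ we take $\cC=[-N,N]^2$. Otherwise $\cC$ is an arbitrary square of side $L$, and we impose no further restriction on the frequency of $v$. For $k\in\Z$ let
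\[
S_k=\{(n_1,n_2,n_3,n_4):\ n_1-n_2+n_3=n_4,\ n_2\ne n_1,n_3,\ \Phi=k\}.
\]
Restrict the first sum in \eqref{fourier} to $S_k$, and insert the Fourier coefficients of $f^\omega$ in the random arguments. This defines a random matrix $G_{k,\cC}$. Its rows are indexed by the tuple of frequencies of the deterministic inputs, and its columns by $n_4$. In case (III) it has a single row.

\begin{lemma}\label{lem:matrix}
There is a random variable $K_2$, with $\|K_2\|_{L^p(\Omega)}\lesssim p^{3/2}$ for $p\ge2$, such that all these matrices satisfy $\|G_{k,\cC}\|_{\ell^2\to\ell^2}\le K_2L^{-1/6}$.
\end{lemma}

We postpone the proof to Appendix \ref{app}.

\begin{proof}[Proof of Proposition \ref{prop:random}]
Let
\[
K_1=1+\sup_LL^{-\theta/5}\|F_L\|_{L^\infty(\R\times\T^2)}+\sup_n\la n\ra^{-\theta/10}|g_n| .
\]
The function $F_L$ is a trigonometric polynomial of degree at most $L$ in $x$ and $L^2$ in $t$. Hence $\|F_L\|_\infty\lesssim L^{4/p}\|F_L\|_{L^p(\T^3)}$. At each point it is a Gaussian of standard deviation $O(L^{1-\alpha_0})=O(L^{\theta/10})$. Summing $p$-th moments for large $p$ gives $\|K_1\|_{L^p(\Omega)}\lesssim\sqrt p$. We take $K=C(K_1^3+K_2)$, which has the stated tail.

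Consider one dyadic term, with the deterministic inputs normalized in $X^0$. If there is one random input, write the inputs as $F_L,w_{N'},v_N$ with $N'\le N$, and put $R=\max(L,N')$. In cases (II) and (III), put $R=L$. Repeat the proof of \eqref{D1}, using $\|F_L\|_{L^4(J\times\T^2)}\lesssim\tau^{1/4}K_1L^{\theta/5}$ for the random factors. In every case this gives
\begin{equation}\label{Ra}
\|\cI\|_{X^0}\lesssim K\tau^{1/4}R^\theta .
\end{equation}

In cases (I)--(III) we have $R=L$, and we claim that also
\begin{equation}\label{Rb}
\|\cI\|_{X^0}\lesssim KL^{-1/6+\theta}.
\end{equation}
By Lemma \ref{lem:transfer}, it suffices to treat free solutions. The diagonal term is acceptable, since the Fourier coefficients of $F_L$ are $O(K_1L^{-1+\theta})$. For the main term, orthogonality allows us to fix the square $\cC$. Then $\Phi$ takes at most $CL^C$ distinct integer values $k$. By Lemma \ref{lem:matrix}, its contribution to \eqref{form} is bounded by
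\[
C\sum_k\min(1,|k-\nu|^{-1})\|G_{k,\cC}\|\lesssim K_2L^{-1/6}\log(2L).
\]
This proves \eqref{Rb}.

The geometric mean of \eqref{Ra} and \eqref{Rb} is $K\tau^{1/8}L^{-1/12+\theta}$. Passing from $X^0$ to $X^s$ costs at most $L^s$. Thus the terms of types (I)--(III) are summable.

It remains to treat the terms with one random input for which
\[
Z:=N'\min(L,N)>L^{11/10}.
\]
Here $Z/L\ge R^{1/10}$. This is clear if $R=L$, and if $R=N'>L$ then $Z/L=N'$. The output has frequency $\lesssim\max(L,N)$, so passing to $X^s$ norms produces the factor
\[
\frac{\max(L,N)^s}{N^sN'^s}=\Bigl(\frac LZ\Bigr)^s\le R^{-s/10}.
\]
With \eqref{Ra} we obtain $K\tau^{1/4}R^{\theta-s/10}$, which is summable since $\theta<s/10$.

In all cases the terms with $N\ge100R$ are summed by orthogonality, and the other dyadic parameters cost only powers of $\log(2R)$. The series in $L$ converge absolutely in operator norm, as Definition \ref{def:adm} requires.
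\end{proof}

For admissible $f$, a solution of \eqref{nls} on $J$ means a function $u=F+v$ with $v\in X^s$ and
\begin{equation}\label{duh}
v=e^{i(t-t_0)\Delta}v(t_0)+\cI(F+v,F+v,F+v).
\end{equation}

\begin{corollary}[Cf.\ \cite{B96}]\label{cor:lwp}
Let $f$ be $K$-admissible and $v_0\in H^s$. Then \eqref{nls} with data $f+v_0$ has a unique maximal solution $F+v$, with $v\in X^s$ on compact subintervals of $[0,T_*)$. If $T_*<\infty$, then $\|v(t)\|_{H^s}\to\infty$ as $t\to T_*$. If $v_0=0$, then $T_*\gtrsim K^{-8}$. On compact subintervals of $[0,T_*)$, the solutions with data $P_{\le L}f+v_0$ converge to $F+v$ in $C_tH^{-1}$.
\end{corollary}

\begin{proof}
By \eqref{tame}, \eqref{Ys} and \eqref{adm}, the right side of \eqref{duh} is a contraction on a ball in $X^s$ of radius $\rho\sim1+\|v(t_0)\|_{H^s}$, provided that $\tau^{s-\theta}\rho^2+K\tau^{1/8}\rho\ll1$. This gives existence, uniqueness, the blow-up criterion and the lower bound on $T_*$. The fixed point depends continuously on the data and on the multilinear maps, which gives the last assertion.
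\end{proof}

\section{Contraction mapping argument and iteration}\label{sec:iter}

\subsection{One time step}
The following proposition separates a finite energy component from a rough component over one short interval.

\begin{proposition}\label{prop:step}
Let $\lambda>0$ be sufficiently small, and let $J=[t_0,t_1]$ have length $\tau=\lambda^{2+\eta}$. Suppose that $f$ is $K$-admissible with $K\lesssim\lambda^{-1/5}$, and that
\[
v(t_0)=a_0+r_0,\qquad\|a_0\|_{H^1_\lambda}\le3\|Q\|_{H^1},\qquad\|r_0\|_{H^s}\le2 .
\]
Then the solution $v$ of \eqref{duh} and the $H^1$ solution $a$ of \eqref{nls} with $a(t_0)=a_0$ both exist on $J$, and $\|v-a\|_{C(J;H^s)}\le3$. Moreover,
\begin{equation}\label{step}
v(t_1)=a(t_1)+h+r_1,\qquad\|h\|_{H^1_\lambda}\le\lambda^{3\eta},\qquad\|r_1\|_{H^s}\le\|r_0\|_{H^s}+\lambda^{3\eta}.
\end{equation}
\end{proposition}

\begin{proof}
If $\|a\|_{X^0}+\lambda\|a\|_{X^1}\lesssim1$, then
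\begin{equation}\label{abds}
\|a\|_Y\lesssim\sum_LL^\theta(\tau L^2)^{1/4}\min\bigl(1,(\lambda L)^{-1}\bigr)\lesssim\lambda^{\eta/4-\theta},\qquad\|a\|_{X^s}\lesssim\lambda^{-s}.
\end{equation}
Note that $\eta/4>2\theta$. By \eqref{tame} with $\sigma=0$ and $\sigma=1$, the solution $a$ is obtained by contraction in this norm, and it satisfies \eqref{abds}.

We solve for $z=v-a$ in a ball of fixed radius in $X^s$. The equation is $z=e^{i(t-t_0)\Delta}r_0+d$, where $d$ is a sum of three kinds of terms. By \eqref{Ys}, $\|z\|_Y\lesssim\lambda^{s-\theta}\|z\|_{X^s}$.

\smallskip\noindent\emph{Terms containing $F$.} By \eqref{adm} and \eqref{abds}, their $X^s$ norm is
\[
O(K\tau^{1/8}\lambda^{-2s})=O(\lambda^{1/20-2s})=O(\lambda^{s}).
\]

\smallskip\noindent\emph{The terms $\cI(a,z,z)$ and $\cI(z,z,z)$.} By \eqref{tame}, their $X^s$ norm is
\[
O(\lambda^{-s}\lambda^{2s-2\theta}+\lambda^{s-\theta})=O(\lambda^{s/2}).
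\]

\smallskip\noindent\emph{The linear terms $\cI(a,a,z)$.} By \eqref{tame},
\[
\|\cI(a,a,z)\|_{X^s}\lesssim\|z\|_{X^s}\|a\|_Y^2+\|a\|_{X^s}\|a\|_Y\|z\|_Y\lesssim\lambda^{\eta/4-2\theta}\|z\|_{X^s}.
\]

The same bounds hold for Lipschitz constants. Hence $z$ exists, $\|z\|_{X^s}\lesssim1$ and $\|d\|_{X^s}\ll1$. In particular $\|z\|_{C(J;H^s)}\le3$.

The last bound is too weak to be summed over all time steps, so we refine it in two ways. First, use the first line of \eqref{tame} with $\sigma=0$, together with $\|P_{\ge L}z\|_{X^0}\lesssim L^{-s}$ and \eqref{Ys}. This gives
\begin{equation}\label{L2}
\|\cI(a,a,z)\|_{X^0}\lesssim\|a\|_{X^0}\|a\|_Y\Bigl(\|z\|_Y+\sum_LL^{\theta-s}m(L)\Bigr)\lesssim\lambda^{s-\theta}.
\end{equation}
Second, choose dyadic numbers $N_1\sim\lambda^{-1-s/4}$ and $N_2\sim\lambda^{-1-s/2}$. We claim that
\begin{equation}\label{highfreq}
\|P_{>N_2}\cI(a,a,z)\|_{X^s}\lesssim\lambda^{s/5}.
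\end{equation}
The bound $\|a\|_{X^1}\lesssim\lambda^{-1}$ implies
\[
\|P_{>N_1}a\|_Y\lesssim\lambda^{s/4-2\theta},\qquad\|P_{>N_1}a\|_{X^s}\lesssim\lambda^{-s+s(1-s)/4}.
\]
By \eqref{tame}, the terms containing $P_{>N_1}a$ satisfy \eqref{highfreq}. In the remaining term both copies of $a$ have frequency at most $N_1$, so $z$ has frequency at least $N_2/2$. By \eqref{D2} and orthogonality, its contribution is
\[
O\Bigl(N_1^\theta\Bigl(\tau N_1+\frac{N_1}{N_2}+\tau^{1/2}\Bigr)\Bigr)=O(\lambda^{s/4-2\theta}).
\]
This proves \eqref{highfreq}.

We have shown that $\|d\|_{X^0}\lesssim\lambda^{s/2}$ and $\|P_{>N_2}d\|_{X^s}\lesssim\lambda^{s/5}$. Set
\[
h=P_{\le N_2}d(t_1),\qquad r_1=e^{i\tau\Delta}r_0+P_{>N_2}d(t_1).
\]
Then $\lambda\|\nabla h\|_2\lesssim\lambda N_2^{1-s}\|d\|_{X^s}\lesssim\lambda^{s/2}$. Since $s/5=4\eta$, \eqref{step} follows for small $\lambda$.
\end{proof}

\subsection{Proofs of the main theorems}

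\begin{proof}[Proof of Theorem \ref{thm:bubble}]
Let $\Omega_\mu=\{K\le\mu^{-1/5}\}$. Proposition \ref{prop:random} gives the bound on its probability. The rest of the proof is deterministic. We choose, in this order, a small $b_*>0$ depending on $\delta$ and $\delta_0$, a large $k_0$, and a small $\lambda_*$.

\smallskip\noindent\emph{Step 1: the profile.} Let $\varphi(y)=\rho\,\chi(b_*y)Q_{b_*}(y)$, with $\rho>0$ chosen so that $E(\varphi)=0$. By \eqref{Qbid}, $\rho=1+O(e^{-c/b_*})$. Thus
\[
\|\varphi-Q_{b_*}\|_{H^1}\lesssim e^{-c/b_*},\qquad\|\varphi-Q\|_{H^1}\lesssim b_* .
\]
For small $\mu$, the function $a_0=[\varphi]_{\mu,0,0}$ has zero energy and zero momentum. By Lemma \ref{lem:tube}(i), it lies in $\cU_{\delta_0}$, with parameters $\lambda_0\sim\mu$ and $b_0\ge b_*/2$.

\smallskip\noindent\emph{Step 2: the induction.} We construct times $0=t_0<t_1<\cdots$ and decompositions $v(t_j)=a_j+r_j$ with $a_j\in\cU_{\delta_0}$. Let $\lambda_j,b_j,\ell_j,\cE_j$ be the quantities attached to $a_j$ in Section \ref{sec:mod}. Put
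\[
k_j=k_0+\ell_j-\ell_0,\qquad\kappa=c_1/6 .
\]
For small $\lambda_*$ we have $k_j\le\ell_j$. The induction hypotheses are that $\ell_0<\dots<\ell_j$ and
\begin{equation}\label{ind}
b_j\ge\frac\kappa{\log k_j},\qquad\cE_j\le e^{(2-\eta)\ell_j},\qquad M(a_j)\le M(\varphi)+b_*,\qquad\|r_j\|_{H^s}\le2 .
\end{equation}
They hold for $j=0$ if $k_0$ is large.

Assume that they hold up to $j$. Then $\lambda_j\lesssim\mu$, so $K\lesssim\lambda_j^{-1/5}$. Apply Proposition \ref{prop:step} on $[t_j,t_{j+1}]$, where $t_{j+1}=t_j+\lambda_j^{2+\eta}$. Let $a(t)$ be the exact solution starting from $a_j$. Define $a_{j+1}=a(t_{j+1})+h$ and $r_{j+1}$ by \eqref{step}.

As long as $a(t)\in\cU_{\delta_0}$, the last bound in \eqref{ode} gives
\[
\lambda(t)=\lambda_j(1+O(\lambda_j^\eta)),\qquad b(t)=b_j+O(\lambda_j^\eta).
\]
The conservation laws, \eqref{ind} and Lemma \ref{lem:tube}(ii) then give
\begin{equation}\label{close}
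b(t)^2+\|\eps(t)\|_{H^1}^2\lesssim b_*+\lambda_j^\eta\ll\min(\delta,\delta_0)^2 .
\end{equation}
By continuity, $a(t)\in\cU_{\delta_0}$ on the whole interval. By Lemma \ref{lem:tube}(i), also $a_{j+1}\in\cU_{\delta_0}$, and the jump changes $b$ and $\ell$ by $O(\lambda_j^{3\eta})$.

Since $b_j\ge\kappa/\log\ell_j\gg\lambda_j^\eta$, we have $b_j/2\le b(t)\le3b_j/2$, and
\[
\Theta\lesssim\lambda_j^\eta+e^{-2c_1/(3b_j)}\ll b_j .
\]
The interval has rescaled length $\int\lambda^{-2}dt\sim\lambda_j^\eta$. Integrating \eqref{ode} and adding the jump, we obtain
\begin{equation}\label{incr}
b_j\lambda_j^\eta\lesssim\ell_{j+1}-\ell_j\lesssim\lambda_j^\eta,\qquad b_{j+1}-b_j\ge-C\lambda_j^\eta\bigl(\lambda_j^\eta+e^{-2c_1/(3b_j)}\bigr).
\end{equation}
In particular $\ell_{j+1}>\ell_j$. We now check the four conditions in \eqref{ind} at $j+1$.

If $b_j\ge2\kappa/\log k_j$, the first is immediate. Otherwise $e^{-2c_1/(3b_j)}\le k_j^{-2}$. Also $\lambda_j^\eta\le\ell_j^{-2}\le k_j^{-2}$. Thus $b_{j+1}\ge b_j-C\lambda_j^\eta k_j^{-2}$, whereas
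\[
\frac\kappa{\log k_j}-\frac\kappa{\log k_{j+1}}\gtrsim\frac{\ell_{j+1}-\ell_j}{k_j\log^2k_j}\gtrsim\frac{\lambda_j^\eta}{k_j\log^3k_j}.
\]
Since $k_j\ge k_0$ is large, the first condition persists.

The quantity $\cE$ changes only at the jump. The bound $\|g\|_4^4\lesssim\lambda^{-2}\|g\|_{H^1_\lambda}^4$ and \eqref{step} give $\cE_{j+1}-\cE_j\lesssim\lambda_j^{3\eta-2}$. On the other hand, by \eqref{incr},
\[
e^{(2-\eta)\ell_{j+1}}-e^{(2-\eta)\ell_j}\gtrsim b_j\lambda_j^{2\eta-2}\gg\lambda_j^{3\eta-2}.
\]
This proves the second condition.

At step $i$, both $M(a_i)$ and $\|r_i\|_{H^s}$ increase by at most $C\lambda_i^{3\eta}$. By \eqref{incr} and $b_i\ge\lambda_i^\eta$,
\begin{equation}\label{sum}
\sum_{i\le j}\lambda_i^{3\eta}\lesssim\sum_{i\le j}e^{-\eta\ell_i}(\ell_{i+1}-\ell_i)\lesssim\mu^\eta .
\end{equation}
This proves the last two conditions for small $\lambda_*$, and closes the induction.

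\smallskip\noindent\emph{Step 3: conclusion.} By \eqref{incr}, $\ell_{j+1}-\ell_j\gtrsim e^{-\eta\ell_j}/\log\ell_j$, so $\ell_j\to\infty$. Let $T=\lim t_j$. Then $T-t_j=\sum_{i\ge j}\lambda_i^{2+\eta}$, and \eqref{ind}, \eqref{incr} give
\[
\sum_{i\ge j}e^{-2\ell_i}(\ell_{i+1}-\ell_i)\lesssim T-t_j\lesssim\sum_{i\ge j}e^{-2\ell_i}(\log k_i)(\ell_{i+1}-\ell_i).
\]
Comparing these sums with integrals, we find
\[
\lambda_j^2\lesssim T-t_j\lesssim\lambda_j^2\log k_j\lesssim\lambda_j^2\log\log(1/\lambda_j).
\]
For $j=0$ the first two inequalities give $T\sim\mu^2$. For $t\in[t_j,t_{j+1})$ we have $T-t\sim T-t_j$ and $\lambda(t)\sim\lambda_j$, and \eqref{rate} follows.

The decomposition \eqref{decomp} holds with $\xi=a-[Q]_{\lambda,x,\gamma}$ and $z=v-a$, by \eqref{close} and Proposition \ref{prop:step}. The center moves by $O(\lambda_j^{1+\eta})$ at step $j$, so it converges by \eqref{sum}. Interpolation gives $\|v(t)\|_{H^s}\lesssim\lambda(t)^{-s}$. The reverse inequality follows by pairing $v(t)$ with $[Q]_{\lambda,x,\gamma}$, whose $H^{-s}$ norm is $O(\lambda^s)$. Hence $\|v(t)\|_{H^s}\to\infty$ as $t\to T$, and $T_*=T$.
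\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Corollary \ref{cor:lwp}, $T_*(f^\omega)\le T$ forces $K\gtrsim T^{-1/8}$. Proposition \ref{prop:random} then gives the upper bound in \eqref{tail}.

For the lower bound, by monotonicity we may assume that $T$ is small. Fix $\varphi$ as in Theorem \ref{thm:bubble}, and put $h_\mu=[\varphi]_{\mu,0,0}$. Let $\pi_0$ and $\pi_\mu$ be the laws of $f^\omega$ and $f^\omega+h_\mu$. By the Cameron--Martin theorem \cite[Section 2.4]{Bog}, these laws are equivalent, and
\[
\Bigl\|\frac{d\pi_\mu}{d\pi_0}\Bigr\|_{L^2(\pi_0)}\le\exp\bigl(C\|h_\mu\|_{H^\alpha}^2\bigr)\le\exp(C\mu^{-2\alpha}).
\]
In particular, $f^\omega$ and $f^\omega+h_\mu$ are both almost surely admissible. By trilinearity and uniqueness, the solution with data $f^\omega+h_\mu$ is the same whether $h_\mu$ is included in $F(0)$ or in $v(0)$. So there is no ambiguity in the set $\mathcal B=\{f:T_*(f)\le T\}$. It is measurable because solutions are constructed by Picard iteration.

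Take $\mu=c\sqrt T$ with $c$ small. Theorem \ref{thm:bubble} and Cauchy--Schwarz give
\[
\frac12\le\pi_\mu(\mathcal B)\le\pi_0(\mathcal B)^{1/2}\exp(C\mu^{-2\alpha}).
\]
This is the lower bound in \eqref{tail}.

For the conditional statements, fix $T$ and let $\mu\to0$, so that $\pi_\mu(\mathcal B)\to1$. By equivalence of the laws, a measurable set $\mathcal A$ satisfies $\pi_0(\mathcal A\cap\mathcal B)>0$ as soon as $\liminf_{\mu\to0}\pi_\mu(\mathcal A)>0$.

The functions $h_\mu$ tend to zero weakly in $L^2$, hence strongly in every negative Sobolev space. Thus $\liminf\pi_\mu(\mathcal O)\ge\pi_0(\mathcal O)$ for every open $\mathcal O\subset H^{-1}$. If $\mathcal O$ is nonempty this is positive, since $\pi_0$ has full support.

Finally,
\[
\mathfrak M(f^\omega+h_\mu)=\mathfrak M(f^\omega)+2\la f^\omega,h_\mu\ra+M(\varphi),
\]
and the middle term has variance $O(\|h_\mu\|_{H^{-\alpha}}^2)\to0$. It therefore suffices to show that the law of $\mathfrak M(f^\omega)$ has full support in $\R$ when $\alpha_0\le\alpha\le1$. The partial sum over $|n|\le N$ has support $[-c_N,\infty)$, where $c_N\to\infty$ because $\alpha\le1$. The remainder is independent of it and tends to zero in $L^2(\Omega)$. This proves the claim and the theorem.
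\end{proof}

\appendix
\section{Random matrix estimates}\label{app}

We prove Lemma \ref{lem:matrix}. Given a tensor $\mathsf h$ and a partition of its indices into two groups $X$ and $Y$, let $\|\mathsf h\|_{X\to Y}$ be the operator norm of the corresponding matrix. We use the random tensor estimate of Deng, Nahmod and Yue \cite[Proposition 4.14]{DNY}, in the moment form given in \cite{Br24}. Here $g^+=g$ and $g^-=\bar g$.

\begin{theorem}\label{thm:tensor}
Let $1\le j\le3$ and fix signs $\iota_1,\dots,\iota_j$. Let $\mathsf h_{xyk_1\dots k_j}$ be a deterministic tensor, with $k_i\in\Z^2$, whose indices range over lattice boxes of bounded dimension and side $O(L)$. Suppose that $\mathsf h$ vanishes whenever $k_i=k_{i'}$ and $\iota_i\ne\iota_{i'}$. Let
\[
G_{xy}=\sum_{k_1,\dots,k_j}\mathsf h_{xyk_1\dots k_j}\prod_{i=1}^jg_{k_i}^{\iota_i}.
\]
Then for $p\ge2$ and $\kappa>0$,
\[
\bigl\|\,\|G\|_{x\to y}\bigr\|_{L^p(\Omega)}\lesssim_\kappa p^{j/2}L^\kappa\max_{B\subset\{1,\dots,j\}}\|\mathsf h\|_{xk_B\to yk_{B^c}}.
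\]
\end{theorem}

\begin{proof}[Proof of Lemma \ref{lem:matrix}]
\emph{Step 1: counting.} On $S_k$ we have
\[
\Phi=-2(n_1-n_2)\cdot(n_3-n_2),\qquad n_1-n_2=n_4-n_3\ne0,\qquad n_3-n_2=n_4-n_1\ne0 .
\]
Fix two of the four frequencies. Each of the other two then determines the last one. It lies on a fixed circle if the fixed pair is $(n_1,n_3)$ or $(n_2,n_4)$, and on a fixed line otherwise. Hence, if it is confined to a square of side $\rho\ge1$, it takes $O(\rho)$ values.

By Schur's test, the squared norm $\|\mathbf 1_S\|_{X\to Y}^2$ is at most the largest number of points of $S$ with given $X$ indices, times the largest number with given $Y$ indices.

\smallskip\noindent\emph{Step 2: a single matrix.} The condition $n_2\ne n_1,n_3$ is the vanishing hypothesis of Theorem \ref{thm:tensor}. The coefficients of $F_L$ are $O(L^{-\alpha_0})$ times Gaussians.

In case (I), denote the frequencies by $n_F,n_w,n_v,n_4$. Step 1 gives
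\[
\|\mathbf 1_{S_k}\|^2_{n_vn_w\to n_Fn_4}\lesssim LN',\qquad\|\mathbf 1_{S_k}\|^2_{n_vn_wn_F\to n_4}\lesssim N'^2\min(L,N),
\]
where the frequency restrictions are understood. Both bounds are at most $L^{33/20}$, because $N'\le L^{11/20}$ and $N'\min(L,N)\le L^{11/10}$. The tensor norms are therefore $O(L^{33/40-\alpha_0})$.

In case (II), the two partitions which isolate $n_v$ or $n_4$ have squared norm $O(L'^2L)$. The other two have squared norm $O(L'L)$. The tensor norms are therefore $O(L'^{1-\alpha_0}L^{1/2-\alpha_0})$.

In case (III), each tensor norm is bounded by the Hilbert--Schmidt norm. There are $O(L'^2L''^2L)$ quadruples, so this norm is $O((L'L'')^{1-\alpha_0}L^{1/2-\alpha_0})$.

In all cases Theorem \ref{thm:tensor} gives
\begin{equation}\label{single}
\bigl\|\,\|G_{k,\cC}\|\,\bigr\|_{L^p(\Omega)}\lesssim p^{3/2}L^{-17/100}.
\end{equation}

\smallskip\noindent\emph{Step 3: uniformity.} There are infinitely many squares $\cC$. However, we claim that for each $L$ there are at most $CL^C$ distinct matrices, up to translation of the indices. A reduction in the same spirit is used in \cite{DNY}.

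The order of the inputs and the relevant dyadic parameters can be chosen in $O(\log^C(2L))$ ways. Let $n^0$ be a corner of $\cC$. If $|n^0|\le100L$, or in case (III), there are $O(L^C)$ choices of $(\cC,k)$ with a nonzero matrix.

Otherwise write $n_v=n^0+n'$ and $n_4=\pm n^0+n''$, with the minus sign when $v$ is the conjugated input. The variables $n'$, $n''$ and the two other frequencies range over $O(L^C)$ tuples. The linear constraint and the conditions $n_2\ne n_1,n_3$ do not depend on $n^0$. For each tuple, the condition $\Phi=k$ is an affine equation in $(n^0,k')\in\R^3$, where $k'=k$ for the plus sign and $k'=k+2|n^0|^2$ for the minus sign.

The matrix depends only on which of these equations are satisfied. That set of equations is determined by the affine subspace it cuts out, and the subspace is cut out by at most three of the equations. There are thus $O(L^{3C})$ possibilities, which proves the claim.

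Let $K_2=\sup L^{1/6}\|G_{k,\cC}\|$, the supremum being over all the matrices. By \eqref{single}, for all large $p$,
\[
\mathbb E K_2^p\le(Cp^{3/2})^p\sum_LL^{C-p/300}\le(C'p^{3/2})^p .
\]
This completes the proof.
\end{proof}

\end{document}
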